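\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{observation}{Observation}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}
\newcommand{\MC}{\textsc{FO Model Checking}}
\newcommand{\CT}{\textsc{FO Counting}}
\newcommand{\SC}{\textsc{Space Cover}}
\newcommand{\ES}{\textsc{Even Set}}
\newcommand{\RI}{\textsc{Restriction Isomorphism}}

\begin{document}

\title{First-Order Model Checking on Sparse Matroids\\ over Finite Fields}
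\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minor-closed classes of matroids representable over a finite field on which first-order model checking is fixed-parameter tractable. Formulas may test colors of elements and linear dependencies among them. If a matrix $A$ over $GF(q)$ represents a matroid with no $M(K_t)$-minor, then a formula $\varphi$ can be evaluated, and its solutions counted, in deterministic time $f(q,t,|\varphi|)\cdot\|A\|^{\OO(1)}$. On a minor-closed class that contains every $M(K_t)$, the problem is AW[$*$]-hard.

The algorithm comes from a matroid version of the theorem of Grohe, Kreutzer and Siebertz. Call a restriction-closed class \emph{nowhere dense} if the simple graphs whose cycle matroids belong to it form a nowhere dense class. Under the usual assumptions on complexity and computability, model checking is fixed-parameter tractable on a restriction-closed class if and only if the class is nowhere dense and \ES{} is fixed-parameter tractable on it. Unconditionally, such a class is nowhere dense if and only if it is monadically stable.

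As one application, \SC{} is fixed-parameter tractable, over every finite field, on every minor-closed class that omits a graphic matroid.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper gives algorithmic meta-theorems for matroids represented over a finite field. Many parameterized problems on graphs and codes ask for a few columns of a matrix that satisfy prescribed linear conditions. \ES{} asks for a dependent set of at most $k$ columns. \SC{} asks for at most $k$ non-terminal columns whose span contains a given set of terminal columns; it generalizes \textsc{Steiner Tree} and \textsc{Multiway Cut}. Both problems are W[1]-hard on binary matroids~\cite{BBE,HLLO}.

Fomin, Golovach, Lokshtanov, Saurabh and Zehavi~\cite{FGLSZ} showed that \SC{} is fixed-parameter tractable (FPT) on bounded-rank perturbations of graphic matroids and on their duals. Their wider aim was to learn which parameterized graph algorithms survive the passage to matroids. They asked how far the tractability of \SC{} extends, in particular among minor-closed classes over finite fields. On graphs, such questions have been answered for all first-order properties at once: a subgraph-closed class is tractable exactly when it is nowhere dense~\cite{DKT,GKS}. We give an answer of this kind for matroids.

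\medskip\noindent\textbf{Our results.}
Let $A$ be a matrix over $\F=GF(q)$ with columns $a_e$, $e\in E$, and let $M(A)$ be its matroid. In a \emph{first-order formula}, variables range over $E$. The atomic formulas are equalities $x=y$, tests for membership in given subsets of $E$, called \emph{colors}, and equations
\[
\lambda_1a_{x_1}+\dots+\lambda_ja_{x_j}=0\qquad(j\ge1,\ \lambda_1,\dots,\lambda_j\in\F).
\]
As $\F$ is finite, these express the predicates ``$x_1,\dots,x_j$ are independent''. Our lower bounds use only the independence predicates and no colors.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\MC\\
\textbf{Input:} A matrix $A$ over $\F$ with colored columns, and a first-order sentence $\varphi$.\\
\textbf{Parameter:} $|\varphi|$.\\
\textbf{Question:} Does $A$ satisfy $\varphi$?
\end{minipage}}
\medskip

\noindent In the more general problem \CT, the formula may have free variables, and the task is to count the tuples that satisfy it. To solve a problem \emph{on a class} $\MM$ means to solve it for all $A$ with $M(A)\in\MM$. No decomposition of $A$ is supplied.

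Let $H^{(\ell)}$ be the graph obtained from $H$ by replacing each edge by a path with $\ell$ edges. We call a class of matroids \emph{nowhere dense} if for every $\ell$ there is a $t$ such that no member has a restriction isomorphic to the cycle matroid $M(K_t^{(\ell)})$. Thus the definition constrains only the graphic restrictions of the members. We prove the following.

\begin{itemize}
\item On an effectively nowhere dense, restriction-closed class, \MC{} and \CT{} are FPT as soon as \ES{} is (Theorem~\ref{thm:nd}). Even an FPT approximation of the girth, with an arbitrary computable ratio, is enough.

\item On $GF(q)$-represented matroids with no $M(K_t)$-minor, both problems are FPT parameterized by $q+t+|\varphi|$, with no further hypothesis (Theorem~\ref{thm:minor}).

\item On every restriction-closed class that is not nowhere dense, \MC{} is AW[$*$]-hard (Theorem~\ref{thm:hard}). This gives dichotomies for minor-closed and for restriction-closed classes (Corollaries~\ref{cor:minor} and~\ref{cor:restr}). In particular, \emph{unless $\mathrm{FPT}=\mathrm{W[1]}$, a minor-closed class is tractable if and only if it omits some graphic matroid}.

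\item For restriction-closed classes, being nowhere dense, monadically stable and dependent are equivalent (Theorem~\ref{thm:stable}).
\end{itemize}

Theorem~\ref{thm:minor} applies to \SC, to \RI{} (does $M(A)$ have a restriction isomorphic to a given $k$-element matroid?), and to counting circuits, independent sets or codewords of size $k$. It answers the question of~\cite{FGLSZ}, over every finite field, for all minor-closed classes that omit a graphic matroid. It also contains their result that \SC{} is FPT in $r+k$ on duals of rank-$r$ perturbed graphic matroids (Corollary~\ref{cor:dual}). On cographic matroids alone it shows that edge \textsc{Multiway Cut}~\cite{Marx} and \textsc{$k$-Way Cut}~\cite{KT} are FPT in the size of the cut.

We do not match the explicit parameter dependence of these special-purpose algorithms. Nor do we cover perturbed graphic matroids themselves: by Theorem~\ref{thm:hard}, first-order logic is intractable there.

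\medskip\noindent\textbf{Previous work.}
On graphs, first-order model checking is FPT on proper minor-closed classes~\cite{FG01}, on classes of bounded expansion~\cite{DKT} and on nowhere dense classes~\cite{GKS}. Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT} recently extended this to all monadically dependent classes. Adler and Adler~\cite{AA} proved the graph version of Theorem~\ref{thm:stable}. These results do not apply directly to matroids. The relations of a matroid have unbounded arity and are given implicitly, so one cannot list them in FPT time. Moreover, the short circuits of a planar graph can already have a complete Gaifman graph.

For matroids over a finite field, Hlin\v{e}n\'y~\cite{Hli} proved that monadic second-order model checking is FPT when the branch-width is bounded. The closest work to ours is that of Gaven\v{c}iak, Kr\'al' and Oum~\cite{GKO}, who proved that first-order model checking is FPT on classes of regular matroids of locally bounded branch-width. Such classes are nowhere dense, because any two elements of $M(K_t^{(\ell)})$ lie in a circuit of size at most $4\ell$, while its branch-width grows with $t$. Since \SC{} is FPT on regular matroids~\cite{FGLS}, Theorem~\ref{thm:nd} covers every effectively nowhere dense class of regular matroids.

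Our proofs use neither Seymour's decomposition nor the structure theory of matroid minors~\cite{GGW}. The only result on excluded minors that we need is the linear density bound of Geelen and Whittle~\cite{GW}. We combine it with Haussler's packing lemma as Davies, Hatzel, Knauer, McCarty and Ueckerdt~\cite{DHKMU} do. Other borrowed ideas are credited where they appear.

\section{Overview of Algorithmic Theorems}\label{sec:overview}

We state the two algorithmic theorems and outline their proofs. Terms not explained here are defined in Section~\ref{sec:prelims}.

\subsection{Nowhere Dense Classes}

A \emph{circuit finder} for a class $\MM$ consists of a computable function $g$ and an algorithm. Given $k$ and a matrix $A$ with $M(A)\in\MM$, the algorithm runs in FPT time with parameter $k$. It either returns a circuit of size at most $g(k)$ or correctly reports that there is no circuit of size at most $k$.

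\begin{theorem}\label{thm:nd}
Let $\F$ be a finite field and let $\MM$ be an effectively nowhere dense, restriction-closed class of $\F$-representable matroids. If $\MM$ has a circuit finder, then \MC{} and \CT{} are FPT on $\MM$.
\end{theorem}

The plan is to add vectors to the matroid until every short dependency is a sum of boundedly many triangles, while the triangles form a nowhere dense graph. Every formula then becomes a formula about this graph.

The added vectors are \emph{chords} of short circuits, that is, partial sums of their dependencies. We cannot add all chords: the chords of the $4$-circuits of $M(K_{2,n})$ already contain $M(K_n)$. In this example one chord, the edge between the two vertices of degree $n$, triangulates every circuit. This suggests the rule that we follow: \emph{add the chords of a circuit only if it shares no chord with a previously chosen circuit of the same size}.

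Section~\ref{sec:structure} shows that this rule preserves sparsity. Its main tool is a splitting lemma. In a sparse matroid, every sufficiently regular two-dimensional array of elements separates into a part attached to the rows and a part attached to the columns. Circuits that link the two parts have a common chord, and the rule forbids choosing two of them.

It remains to find the circuits. The finder may keep returning circuits that are already triangulated, and it cannot be called on the added vectors. In Section~\ref{sec:nd} we use the sparsity of the graph built so far to produce a small family of restrictions that contain no triangulated circuit. If some short dependency is still unexplained, then one of these restrictions has small girth, and the finder has to return something new.

\subsection{Matroids with No Clique Minor}

\begin{theorem}\label{thm:minor}
There are a computable function $f$, an absolute constant $c$ and a deterministic algorithm with the following property. Given $q$, $t$, a first-order formula $\varphi$ and a colored matrix $A$ over $GF(q)$ such that $M(A)$ has no $M(K_t)$-minor, it solves \CT, and hence \MC, in time $f(q,t,|\varphi|)\cdot\|A\|^{c}$.
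\end{theorem}

These matroids form a nowhere dense class, so only a circuit finder is missing. Submodular minimization finds a set whose nullity is more than a $1/(k+1)$ fraction of its size. In such a set, some two fundamental circuits are nearly equal, and their difference is short. The details are in Section~\ref{sec:minor}.

\section{Preliminaries}\label{sec:prelims}

We follow Oxley~\cite{Oxley} for matroid terminology. We write $[n]=\{1,\dots,n\}$, and $\|A\|$ for the size of $A$. Throughout, $\F=GF(q)$, and classes are closed under isomorphism.

\paragraph{Vectors and Matroids.}
A \emph{dependency} of a family of vectors $(v_e)_{e\in X}$ is a vector $\lambda\in\F^X$ with $\sum_e\lambda_ev_e=0$. For $Y\subseteq X$, the vector $\lambda|_Y$ agrees with $\lambda$ on $Y$ and is zero elsewhere. We identify $\F^Y$ with the vectors of $\F^X$ supported in $Y$.

A nonzero vector of a subspace $L\subseteq\F^X$ is \emph{elementary} if its support is minimal. These supports are the circuits of a matroid $M[L]$ on $X$, which is represented by any family whose space of dependencies is $L$. Every $\lambda\in L$ is a sum of elementary vectors supported in $\supp\lambda$. Hence $\lambda|_Q\in L$ for every component $Q$ of $M[L]$. The coordinate functionals on $L$ represent the dual of $M[L]$. Recall that the dual of a connected matroid is connected, and that any two elements of a connected matroid lie in a common cocircuit.

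\paragraph{Points, Triangles and Chords.}
A \emph{point} is a nonzero vector whose first nonzero entry is $1$. We regard a finite set $P$ of points as a simple matroid. A \emph{triangle} is a circuit of size three, and a \emph{triangle dependency} is a dependency whose support is a triangle. The graph $\Delta(P)$ has vertex set $P$, and two points are adjacent if a triangle of $P$ contains both.

Let $C$ be a circuit of points, let $\lambda$ be a dependency with support $C$, and let $S\subseteq C$ satisfy $2\le|S|\le|C|-2$. The point $w$ parallel to the nonzero vector
\[
\sum_{u\in S}\lambda_uu=-\sum_{u\in C\setminus S}\lambda_uu
\]
is a \emph{chord} of $C$. It need not belong to $P$. It \emph{splits} $C$ into the smaller circuits $S\cup\{w\}$ and $(C\setminus S)\cup\{w\}$, and $\lambda$ is the sum of a dependency of the first and a dependency of the second. A triangle has no chord, and a circuit of size $s\ge4$ has between $1$ and $2^s$ chords.

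\paragraph{Sparsity.}
Let $\tau\colon\{1,2,\dots\}\to\{3,4,\dots\}$. A graph is \emph{$\tau$-sparse} if for no $\ell$ does it have a subgraph isomorphic to $K_{\tau(\ell)}^{(\ell)}$. A matroid is \emph{$\tau$-sparse} if for no $\ell$ does it have a restriction isomorphic to $M(K_{\tau(\ell)}^{(\ell)})$. A class of graphs or matroids is \emph{nowhere dense} if its members are $\tau$-sparse for a common $\tau$, and \emph{effectively} so if $\tau$ can be chosen computable. For graphs this is one of the standard definitions~\cite{NO}. We say that something is \emph{computable from $\tau$} if an algorithm with access to the values of $\tau$ computes it.

The \emph{depth} of a rooted forest is the largest number of vertices on a root-to-leaf path. A graph has \emph{treedepth} at most $D$ if there is a rooted forest of depth at most $D$ on its vertices such that each edge joins a vertex to one of its ancestors. Such a graph has no path on $2^D$ vertices.

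\begin{proposition}[\cite{Dvo,NO,Zhu}]\label{prop:color}
There is an algorithm that, given an $n$-vertex graph $G$ and an integer $d$, computes in FPT time with parameter $d$ a vertex coloring in which any $d$ or fewer color classes induce a graph of treedepth at most $d$. Let $\varepsilon>0$ be rational. If $G$ is $\tau$-sparse, then the coloring has at most $cn^\varepsilon$ colors and $G$ is $cn^\varepsilon$-degenerate, where $c$ is computable from $\tau$, $d$ and $\varepsilon$.
\end{proposition}

Here~\cite{NO} bounds the weak coloring numbers, \cite{Dvo} computes a vertex order that approximates them, and~\cite{Zhu} turns the order into a coloring.

\paragraph{Parameterized Complexity and Logic.}
\emph{FPT time} with parameter $k$ means $f(k)$ times a polynomial in the input size, with $f$ computable. The \emph{Gaifman graph} of a relational structure joins two elements if they occur in a common tuple. We use two further results.

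\begin{proposition}[\cite{GKS,GS}]\label{prop:gks}
Let $\mathcal G$ be an effectively nowhere dense class of graphs. Given a vertex-colored $n$-vertex graph from $\mathcal G$ and a first-order formula $\varphi$, one can count the tuples satisfying $\varphi$ (or decide $\varphi$, if it is a sentence) in time $f(|\varphi|)\cdot n^2$, with $f$ computable.
\end{proposition}

\begin{proposition}[\cite{NSS}]\label{prop:univ}
Given a set $U$ and an integer $h$, one can compute in time $2^{\OO(h)}|U|^{\OO(1)}$ a family of subsets of $U$ with the following property. For all disjoint $Y,Y'\subseteq U$ with $|Y|+|Y'|\le h$, some member contains $Y$ and is disjoint from $Y'$.
\end{proposition}

\section{Sparse Extensions of Sparse Matroids}\label{sec:structure}

This section contains the structural part of the proof of Theorem~\ref{thm:nd}. Its outcome is Lemma~\ref{lem:system}.

\subsection{Homogeneous Arrays}

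An \emph{$(n,p)$-array} in a set of points $P$ is a family of points $x_{ij}^a\in P$, not necessarily distinct, where $i,j\in[n]$ and $a\in[p]$. We call $(i,j)$ a \emph{cell} and $a$ a \emph{position}. A position $a$ is \emph{constant} if $x^a_{ij}$ is the same in all cells. For $\lambda\in\F^p$, put
\[
x_{ij}(\lambda)=\sum_{a\in[p]}\lambda_ax_{ij}^a .
\]
Sets $I,J\subseteq[n]$ determine a \emph{subarray} with cells $I\times J$. The array is \emph{homogeneous} if any two subarrays with the same dimensions have the same dependencies, when their rows and their columns are matched in increasing order. This is a finite form of indiscernibility, a standard tool in the study of monadic stability and dependence~\cite{BL,DMST}.

A subarray of given dimensions has only finitely many possible spaces of dependencies, because $\F$ is finite. So the product Ramsey theorem~\cite{GRS}, applied once for each pair of dimensions, gives the following.

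\begin{observation}\label{obs:ramsey}
From $n,p,q,c$ one can compute an $N$ such that every $(N,p)$-array whose cells carry labels from a set of size $c$ has a homogeneous $(n,p)$-subarray in which all cells have the same label.
\end{observation}

For a homogeneous array we define three subspaces of $\F^p$:
\begin{align*}
L_1&=\{\lambda: x_{ij}(\lambda)=x_{ij'}(\lambda)\},\qquad
L_2=\{\lambda: x_{ij}(\lambda)=x_{i'j}(\lambda)\},\\
L&=\{\lambda: x_{ij}(\lambda)-x_{i'j}(\lambda)=x_{ij'}(\lambda)-x_{i'j'}(\lambda)\}.
\end{align*}
By homogeneity, each equation holds for one choice of $i\ne i'$ and $j\ne j'$ if and only if it holds for all choices. Thus $\lambda\in L_1$ means that $x_{ij}(\lambda)$ depends only on $i$, and $\lambda\in L_2$ means that it depends only on $j$. Both spaces lie in $L$.

\begin{lemma}\label{lem:shift}
In a homogeneous array, let $I\subseteq[n]$ consist of even numbers, and suppose that $\sum_{i,j\in I}x_{ij}(\lambda_{ij})=0$, where $\lambda_{ij}\in\F^p$. Then
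\begin{equation}\label{eq:shift}
\sum_{j\in I}\bigl(x_{ij}(\lambda_{ij})-x_{i-1,j}(\lambda_{ij})\bigr)=0\qquad\text{for every }i\in I,
\end{equation}
and every $\lambda_{ij}$ belongs to $L$.
\end{lemma}

\begin{proof}
Replacing row $i$ by row $i-1$ preserves the order of the rows, so it preserves the given dependency. Subtracting the two dependencies gives~\eqref{eq:shift}. This is a dependency of the subarray $\{i-1,i\}\times I$. Replace column $j$ by column $j-1$ in it and subtract again. The result is the equation that defines $L$, for the vector $\lambda_{ij}$.
\end{proof}

\subsection{The Splitting Lemma}

Let $m(\tau,p)=\max\{\tau(2\ell)^2:\ell\in[p]\}$.

\begin{lemma}\label{lem:split}
Let $P$ be $\tau$-sparse, let $m=m(\tau,p)$, and consider a homogeneous $(n,p)$-array in $P$ with $n\ge2m$. There is a partition $(X_1,X_2)$ of $[p]$, with possibly empty parts, such that
\begin{equation}\label{eq:split}
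\lambda|_{X_1}\in L_1\quad\text{and}\quad\lambda|_{X_2}\in L_2\qquad\text{for all }\lambda\in L.
\end{equation}
\end{lemma}

\begin{proof}
We first show that \emph{every elementary vector of $L$ lies in $L_1\cup L_2$}. Suppose that $\lambda$ is a counterexample. Put $\ell=|\supp\lambda|$ and $I=\{2,4,\dots,2m\}$. We determine all dependencies of the family
\begin{equation}\label{eq:family}
(x_{ij}^a:\ i,j\in I,\ a\in\supp\lambda).
\end{equation}
Let $\sum_{i,j\in I}x_{ij}(\lambda_{ij})=0$ with $\supp\lambda_{ij}\subseteq\supp\lambda$. Lemma~\ref{lem:shift} gives $\lambda_{ij}\in L$. As $\lambda$ is elementary, $\lambda_{ij}=c_{ij}\lambda$ for some $c_{ij}\in\F$. The vector $x_{ij}(\lambda)-x_{i-1,j}(\lambda)$ does not depend on $j$, since $\lambda\in L$, and it is nonzero, since $\lambda\notin L_2$. So~\eqref{eq:shift} gives $\sum_jc_{ij}=0$ for every $i$. By symmetry, $\sum_ic_{ij}=0$ for every $j$. Conversely, every matrix $(c_{ij})$ with zero row and column sums gives a dependency, because $x_{ij}(\lambda)=x_{i1}(\lambda)+x_{1j}(\lambda)-x_{11}(\lambda)$.

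Scale each $x^a_{ij}$ by $\lambda_a$. The dependencies are then exactly the $\F$-valued circulations of $K_{m,m}^{(\ell)}$, where the cell $(i,j)$ is the path directed from the $i$th vertex of one side to the $j$th vertex of the other. Hence~\eqref{eq:family} represents $M(K_{m,m}^{(\ell)})$. This matroid is simple, so the points in~\eqref{eq:family} are distinct and form a restriction of $P$. But $K_{m,m}^{(\ell)}$ contains $K_{\tau(2\ell)}^{(2\ell)}$, a contradiction.

Next, let $Q$ be a component of $M[L]$ and put $L_Q=L\cap\F^Q$. We show that \emph{$L_Q\subseteq L_1$ or $L_Q\subseteq L_2$}. Otherwise there are nonzero linear functionals $f_1,f_2$ on $L_Q$ that vanish on $L_Q\cap L_1$ and $L_Q\cap L_2$, respectively. The coordinate functionals indexed by $Q$ span the dual space of $L_Q$ and represent a connected matroid. Add $f_1$ and $f_2$ as two new elements. Each is nonzero and spanned by the old elements, so the matroid stays connected, and some cocircuit contains both.

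The complement of this cocircuit is a hyperplane consisting of coordinate functionals. Their common kernel is spanned by one nonzero vector $\lambda\in L_Q$. Every vector of $L$ supported in $\supp\lambda$ lies in this kernel, so $\lambda$ is elementary. Neither $f_1$ nor $f_2$ is spanned by the hyperplane, so neither vanishes on $\lambda$. Thus $\lambda\notin L_1\cup L_2$, contrary to the first part.

Let $X_1$ be the union of the components $Q$ with $L_Q\subseteq L_1$, and let $X_2=[p]\setminus X_1$. Since $\lambda|_Q\in L_Q$ for all $\lambda\in L$ and all components $Q$, we obtain~\eqref{eq:split}.
\end{proof}

We call a partition satisfying~\eqref{eq:split} a \emph{splitting}. The unit vector of a constant position lies in $L_1\cap L_2$. Therefore moving a constant position to the other part of a splitting gives another splitting.

\begin{lemma}\label{lem:common}
Let $(X_1,X_2)$ be a splitting of a homogeneous array, and let $Q\subseteq[p]$. Suppose that in each cell the points $x_{ij}^a$, $a\in Q$, are distinct and form a circuit $C_{ij}$. If each of $Q\cap X_1$ and $Q\cap X_2$ contains a non-constant position, then some point is a chord of every $C_{ij}$.
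\end{lemma}

\begin{proof}
By homogeneity there is a vector $\lambda$ with support $Q$ such that $x_{ij}(\lambda)=0$ in all cells. In particular, $\lambda\in L$. In the equation
\[
x_{ij}(\lambda|_{X_1})=-x_{ij}(\lambda|_{X_2}),
\]
the left side depends only on $i$ and the right side only on $j$. So both equal a fixed vector $z$. If $Q\cap X_1$ or $Q\cap X_2$ consisted of one position, that position would therefore be constant. Hence both sets have at least two positions, and the point parallel to $z$ is a chord of every $C_{ij}$.
\end{proof}

\subsection{Triangles and Chords}

We apply the splitting lemma twice. In both proofs it is enough to exclude $K_{N,N}^{(\ell)}$ for an $N$ computable from $\ell$ and the given data, because $K_{2N}^{(\ell)}$ contains $K_{N,N}^{(\ell)}$.

\begin{lemma}\label{lem:triangle}
If a set of points $P$ is $\tau$-sparse, then the graph $\Delta(P)$ is $\tau'$-sparse, where $\tau'$ is computable from $\tau$ and $q$.
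\end{lemma}

\begin{proof}
Suppose that $\Delta(P)$ contains $K_{N,N}^{(\ell)}$, with branch vertices $u_1,\dots,u_N$ and $v_1,\dots,v_N$. Form an array with $p=2\ell+1$ positions. In the cell $(i,j)$, list the path
\[
u_i=x_{ij}^1,\ x_{ij}^2,\ \dots,\ x_{ij}^{\ell+1}=v_j,
\]
and then, for each of its $\ell$ edges, a point that completes the edge to a triangle. If $N$ is large, Observation~\ref{obs:ramsey} and Lemma~\ref{lem:split} give a homogeneous subarray with a splitting $(X_1,X_2)$.

None of the first $\ell+1$ positions is constant. The first unit vector lies in $L_1\setminus L_2$, so $1\in X_1$. Likewise $\ell+1\in X_2$. Hence $a\in X_1$ and $a+1\in X_2$ for some $a\in[\ell]$. By Lemma~\ref{lem:common}, the triangles chosen for the edges $x_{ij}^ax_{ij}^{a+1}$ have a chord. This is impossible.
\end{proof}

\begin{lemma}\label{lem:chords}
Let $P$ be $\tau$-sparse, let $s\ge4$, and let $\CC$ be a family of $s$-element circuits of $P$, no two of which have a common chord. Let $P^+$ consist of $P$ and all chords of members of $\CC$. Then $P^+$ is $\tau^+$-sparse, where $\tau^+$ is computable from $\tau$, $q$ and $s$.
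\end{lemma}

\begin{proof}
Suppose that $P^+$ has a restriction $M(K_{N,N}^{(\ell)})$. Let $y_{ij}^1,\dots,y_{ij}^\ell$ be the points corresponding to the edges of the path between the $i$th vertex of one side and the $j$th vertex of the other. If $y_{ij}^h\in P$, put $C_{ij}^h=\{y_{ij}^h\}$. Otherwise let $C_{ij}^h$ be the member of $\CC$ that has $y_{ij}^h$ as a chord.

Fix a linear order on $P$. Form an array in $P$ with $p=s\ell$ positions, divided into blocks $Q_1,\dots,Q_\ell$ of size $s$. In the cell $(i,j)$, the block $Q_h$ lists $C^h_{ij}$ in increasing order; a single point is repeated $s$ times. Then $y_{ij}^h=x_{ij}(\mu_h)$ for some $\mu_h\in\F^{Q_h}$. Label the cell by $\mu_1,\dots,\mu_\ell$ and by the sizes of the sets $C_{ij}^h$. If $N$ is large, we can pass to a homogeneous subarray of side $2m(\tau,p)\ge4$ with a single label. Renumber its rows and columns from $1$, and take a splitting $(X_1,X_2)$.

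No block $Q_h$ has non-constant positions in both parts. Indeed, suppose first that $Q_h$ lists circuits. Then Lemma~\ref{lem:common} would give them a common chord, so they would all be the same member of $\CC$. Thus $y_{ij}^h=x_{ij}(\mu_h)$ would be the same point in all cells, which it is not. Suppose now that $Q_h$ repeats the point $y^h_{ij}$, and that $a\in Q_h\cap X_1$ and $a'\in Q_h\cap X_2$. The difference of the unit vectors of $a$ and $a'$ lies in $L$. By~\eqref{eq:split}, $y_{ij}^h$ would depend only on $i$ and only on $j$, giving the same contradiction.

After moving constant positions, we may therefore assume that each block lies within one part. By symmetry, assume that $H=\{h:Q_h\subseteq X_1\}$ is nonempty.

The four paths with $i,j\in\{2,4\}$ form a cycle. Hence
\[
\sum_{i,j\in\{2,4\}}\ \sum_{h\in[\ell]}c_{ij}^hy_{ij}^h=0
\]
for some nonzero coefficients $c_{ij}^h$. Lemma~\ref{lem:shift} shows that $\lambda=\sum_hc_{22}^h\mu_h$ lies in $L$. Therefore $\lambda|_{X_1}=\sum_{h\in H}c_{22}^h\mu_h$ lies in $L_1$, and so
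\[
\sum_{h\in H}c_{22}^hy_{11}^h=\sum_{h\in H}c_{22}^hy_{12}^h .
\]
This is a nonzero dependency on the edges of two paths whose union is a tree, a contradiction.
\end{proof}

\subsection{Chord Systems}

\begin{definition}
Let $P$ be a set of points and let $b\ge4$. A \emph{$b$-system} over $P$ is a sequence of families $\CC_b,\CC_{b-1},\dots,\CC_4$ with the following property. Put $U_b=P$, and let $U_{s-1}$ consist of $U_s$ and all chords of members of $\CC_s$. Then each $\CC_s$ consists of $s$-element circuits of $U_s$, no two of which have a common chord. The set $U=U_3$ is the \emph{extension} given by the system.
\end{definition}

\begin{lemma}\label{lem:system}
Let $U$ be the extension given by a $b$-system over a $\tau$-sparse set $P$. Then $\Delta(U)$ is $\tau^*$-sparse, and both $|U|$ and $\sum_s|\CC_s|$ are at most $c|P|^3$. Here $\tau^*$ and $c$ are computable from $\tau$, $q$ and $b$.
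\end{lemma}

\begin{proof}
To obtain $\tau^*$, apply Lemma~\ref{lem:chords} for $s=b,\dots,4$ and then Lemma~\ref{lem:triangle}.

Any two points of a circuit $C\in\CC_s$ form a triangle with a chord of $C$. So $C$ is a clique of the $\tau^*$-sparse graph $\Delta(U)[U_s]$. By Proposition~\ref{prop:color}, this graph is $c_1|U_s|^{1/b^2}$-degenerate for some $c_1\ge1$. It therefore has at most $c_1^b|U_s|^{1+1/b}$ cliques of size $s$, and $|U_{s-1}|\le(1+2^bc_1^b)|U_s|^{1+1/b}$. The bound on $|U|$ follows, as $(1+1/b)^b<3$. Finally, $|\CC_s|\le|U|$, because the members of $\CC_s$ have disjoint nonempty sets of chords.
\end{proof}

\section{FPT on Nowhere Dense Classes}\label{sec:nd}

We now prove Theorem~\ref{thm:nd}. Let the members of $\MM$ be $\tau$-sparse, and fix a circuit finder with function $g$. For the input matrix $A$, let $P$ be the set of points parallel to its nonzero columns. Every subset of $P$ is isomorphic to a restriction of $M(A)$, and so belongs to $\MM$. The theorem reduces to the following statement.

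\begin{lemma}\label{lem:main}
Given $P$ and $k$, one can compute in FPT time with parameter $k$ a set of points $U\supseteq P$ such that
\begin{enumerate}
\item[(i)] $\Delta(U)$ is $\tau^*$-sparse, where $\tau^*$ is computable from $\tau$, $q$, $g$ and $k$;
\item[(ii)] every dependency of $P$ with at most $k$ nonzero entries is a sum of at most $\rho$ triangle dependencies of $U$, where $\rho$ is computable from $q$ and $k$.
\end{enumerate}
\end{lemma}

We give the reduction first. The rest of the section proves the lemma.

\subsection{Reduction to a Graph Problem}\label{sec:reduction}

The function $\tau^*$ depends on the formula. We therefore need a uniform version of Proposition~\ref{prop:gks}, which we get by subdividing edges.

\begin{lemma}\label{lem:uniform}
Let $\tau_\kappa(\ell)$ be a computable function of positive integers $\kappa$ and $\ell$. Suppose that we are given $\kappa$, a formula $\psi$, and a structure with relations of arity at most three whose Gaifman graph is $\tau_\kappa$-sparse. Then the tuples satisfying $\psi$ can be counted in FPT time with parameter $\kappa+|\psi|$, and the exponent is an absolute constant.
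\end{lemma}

\begin{proof}
We encode the structure as a colored graph. Mark its elements and keep its unary relations as colors. For each tuple of another relation, add a vertex colored by the name of the relation. Join this vertex to the $i$th entry of the tuple by a path with $\kappa$ inner vertices of color $i$. From $\psi$ and $\kappa$ we can compute a formula that defines the same tuples in this graph.

By Proposition~\ref{prop:gks}, it remains to check that these graphs, over all $\kappa$ together, form an effectively nowhere dense class. Suppose that one of them contains $K_N^{(\ell)}$ with $N\ge5$. The new vertices have degree at most three, so the branch vertices are elements of the structure. This forces $\kappa<\ell$. Suppressing the new vertices gives a subdivision of $K_N$ in the Gaifman graph whose paths have at most $\ell$ edges. By Ramsey's theorem applied to their lengths, $N$ is bounded by a computable function of $\ell$ and of the values $\tau_\kappa(\ell')$ with $\kappa,\ell'\le\ell$.
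\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nd}, assuming Lemma~\ref{lem:main}]
Compute $U$ for $k=|\varphi|$. Define a structure on the disjoint union of $E$ and $U$ with the following relations:
\begin{itemize}
\item the set $E$ and its colors;
\item for each nonzero $\alpha\in\F$, the pairs $(e,u)\in E\times U$ with $a_e=\alpha u$;
\item for all nonzero $\alpha,\beta,\gamma\in\F$, the triples $(u,v,w)$ of distinct points of $U$ with $\alpha u+\beta v+\gamma w=0$.
\end{itemize}
Its Gaifman graph is $\Delta(U)$ with additional vertices of degree at most one, so it is $\tau^*$-sparse.

Consider an atomic equation $\sum_{i\le j}\lambda_ia_{x_i}=0$ of $\varphi$. Discard the zero columns, and write the others as $a_{x_i}=\alpha_iu_i$ with $u_i\in P$. Let $\xi\in\F^U$ be the formal sum of the points $u_i$ with coefficients $\lambda_i\alpha_i$. The equation holds if and only if $\xi$ is a dependency. By~(ii), this happens if and only if $\xi$ is a sum of at most $\rho$ triangle dependencies.

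The last condition is first-order in the new structure. We quantify over the points $u_i$ and the points of the triangles, and take a disjunction over the finitely many choices of coefficients. Once the coefficients are fixed, equality of two formal sums depends only on which of the points coincide.

Replace every atomic equation in this way, and restrict the original variables to $E$. The resulting formula defines the same tuples as $\varphi$. Apply Lemma~\ref{lem:uniform} with $\kappa=k$.
\end{proof}

\subsection{Enlarging a System}

Let $U$ be a set of points. A circuit $C\subseteq U$ is \emph{triangulated in $U$} if it is a triangle, or if some chord $w\in U$ splits it into two circuits that are triangulated in $U$.

\begin{lemma}\label{lem:insert}
Let $U$ be the extension given by a $b$-system over $P$. Given a circuit $C\subseteq P$ of size at most $b$ that is not triangulated in $U$, one can find in time $2^{\OO(b)}(\|A\|+|U|)^{\OO(1)}$ a $b$-system over $P$ with one more circuit.
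\end{lemma}

\begin{proof}
We maintain a circuit $C$ that is not triangulated in $U$ and satisfies $C\subseteq U_s$, where $s=|C|$. This holds initially, and it implies $s\ge4$.

If $C$ shares no chord with any member of $\CC_s$, then $C\notin\CC_s$, and we add it to $\CC_s$. The sets $U_{s'}$ can only grow, so the result is a $b$-system.

Otherwise $C$ has a chord $w\in U_{s-1}$. It splits $C$ into two smaller circuits, and one of them, $C'$, is not triangulated in $U$. We have $C'\subseteq U_{s-1}\subseteq U_{|C'|}$, so we may continue with $C'$. As the size decreases, we eventually add a circuit.

To avoid testing which part is triangulated, run the procedure on both parts, stop a branch when it reaches a triangle, and halt at the first addition. The quantity $|C|-2$ is additive under splitting, so there are fewer than $2b$ calls.
\end{proof}

\subsection{Closed Sets}

A set $Z\subseteq U$ is \emph{closed} if no triangle of $U$ has exactly two points in $Z$. Let $N_Z\subseteq\F^Z$ be the span of the triangle dependencies of $Z$. Every vector of $N_Z$ is a dependency of $Z$, but $Z$ may have other dependencies.

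\begin{lemma}\label{lem:closed}
Let $Z$ be closed and let $C$ be triangulated in $U$. If $|C\setminus Z|\le1$, then $C\subseteq Z$ and the dependencies of $C$ belong to $N_Z$.
\end{lemma}

\begin{proof}
For a triangle this follows from the definitions. Otherwise, let $w$ split $C$ into triangulated circuits $C_1$ and $C_2$. Name them so that $C_1\setminus\{w\}\subseteq Z$. By induction the claim holds for $C_1$. In particular $w\in Z$, so induction applies to $C_2$ as well. Every dependency of $C$ is a sum of dependencies of $C_1$ and $C_2$.
\end{proof}

We cover all small closed sets by a few closed sets of bounded treedepth. The argument is modeled on random separation~\cite{CCC} and on the covering lemma for independent sets of Lokshtanov et al.~\cite{LPSSZ}.

\begin{lemma}\label{lem:cover}
Let $\Delta(U)$ be $\tau^*$-sparse, let $d\ge1$, and put $D=2^d$. One can compute a family $\ZZ$ of closed subsets of $U$ such that
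\begin{itemize}
\item $\Delta(U)[Z]$ has treedepth at most $D$ for every $Z\in\ZZ$, and
\item every closed set of size at most $d$ is contained in a member of $\ZZ$.
\end{itemize}
Given the triangles of $U$, the time is $c|U|^{\OO(1)}$, where $c$ is computable from $\tau^*$ and $d$.
\end{lemma}

\begin{proof}
Color $\Delta(U)$ by Proposition~\ref{prop:color}. Taking $\varepsilon=1/d$ shows that there are at most $c'|U|$ sets $W$ that are unions of at most $d$ color classes. For each such $W$, compute a depth-first search forest of $\Delta(U)[W]$. It has depth at most $D$, and each edge of $\Delta(U)[W]$ joins a vertex to an ancestor.

Take the family of Proposition~\ref{prop:univ} for $h=dD$. For each $W$ and each member $S$ of the family, start with $Z=W\cap S$. While some triangle of $U$ has exactly two points in $Z$, one of the two is a descendant of the other; delete this descendant from $Z$. Put the final set into $\ZZ$. It is closed and induces a graph of treedepth at most $D$.

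Let $Y$ be closed with $|Y|\le d$. Choose $W\supseteq Y$. Choose $S$ that contains $Y$ and avoids every ancestor of a point of $Y$ that is not itself in $Y$. Suppose that the procedure deletes a point of $Y$, and let $y$ be the first such point. Then some triangle meets $Z$ exactly in $y$ and an ancestor $y'$ of $y$. As $y'\in S$, we have $y'\in Y$. As $Y$ is closed, the third point of the triangle lies in $Y\subseteq Z$, a contradiction.
\end{proof}

\subsection{Dependencies of Bounded Treedepth}

Part~(a) below is a form of the known fact that matroids of bounded contraction-depth have bounded circuits; see~\cite{DKO}. We include the short proof.

\begin{lemma}\label{lem:depth}
Let $\Theta\subseteq\F^Z$ be a set of nonzero vectors with span $N$. Suppose that there is a rooted forest on $Z$ of depth at most $D$ in which the support of each member of $\Theta$ lies on a root-to-leaf path. Then
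\begin{enumerate}
\item[(a)] every circuit of $M[N]$ has at most $2^D-1$ elements;
\item[(b)] every $\lambda\in N$ with at most $k$ nonzero entries is a linear combination of at most $k2^{D+1}$ members of $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use induction on $D$, the case $D=0$ being trivial. The space $N$ is a direct sum over the trees of the forest, so we may assume that there is one tree, with root $z$. Let $N'$ arise from $N$ by erasing the coordinate $z$. It satisfies the hypothesis with depth $D-1$.

Let $C$ be a circuit of $M[N]$. The vectors of $N$ supported in $C\cup\{z\}$ form a space of dimension at most two. Hence so do the vectors of $N'$ supported in $C\setminus\{z\}$. The latter space is spanned by elementary vectors of $N'$, and it contains a vector with support $C\setminus\{z\}$. So $C\setminus\{z\}$ is covered by at most two circuits of $M[N']$, and $|C|\le2(2^{D-1}-1)+1=2^D-1$.

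(b) Add a new coordinate for each $\theta\in\Theta$, and consider
\[
\widehat N=\Bigl\{\Bigl(\sum_{\theta\in\Theta}c_\theta\theta,\ c\Bigr):c\in\F^\Theta\Bigr\}\subseteq\F^Z\times\F^\Theta .
\]
Attach the coordinate $\theta$ as a leaf below the deepest vertex of $\supp\theta$. Then $\widehat N$ satisfies the hypothesis with depth $D+1$. Lift $\lambda$ to a vector $\widehat\lambda\in\widehat N$, and write $\widehat\lambda$ as a sum of elementary vectors supported in $\supp\widehat\lambda$. Their projections to $\F^Z$ lie in $\F^{\supp\lambda}$ and sum to $\lambda$. So at most $k$ of these projections already span $\lambda$. By~(a), each projection is a combination of fewer than $2^{D+1}$ members of $\Theta$.
\end{proof}

A triangle of $Z$ is a clique of $\Delta(U)[Z]$. Thus, if this graph has treedepth at most $D$, the lemma applies to the triangle dependencies of $Z$ and their span $N_Z$.

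\subsection{The Algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Set
\[
d=q^k,\qquad D=2^d,\qquad k'=k2^D,\qquad \rho=k2^{D+1},\qquad b=\max\{4,g(k')\}.
\]
Note that $k'$ is chosen before $b$; this is why $g$ may be arbitrary. Start with the $b$-system over $P$ in which all families are empty, and repeat the following round.

\begin{enumerate}
\item Compute the extension $U$, its triangles, and the family $\ZZ$ of Lemma~\ref{lem:cover}.
\item For each $Z\in\ZZ$, compute a basis $B_Z$ of the set $Z\cap P$ in the matroid $M[N_Z]$.
\item For each $Z\in\ZZ$, run the circuit finder with parameter $k'$ on the set of points $B_Z\subseteq P$.
\item If some call returns a circuit $C$, enlarge the system by Lemma~\ref{lem:insert}. Otherwise output $U$ and stop.
\end{enumerate}

\emph{Step 4 is valid.} A returned circuit $C\subseteq B_Z$ has size at most $b$. If it were triangulated in $U$, its dependencies would lie in $N_Z$ by Lemma~\ref{lem:closed}. This is impossible, because $B_Z$ is independent in $M[N_Z]$.

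\emph{Running time and property (i).} Lemma~\ref{lem:system} applies to the system in every round. So $\Delta(U)$ is always $\tau^*$-sparse, $|U|\le c|P|^3$, and there are at most $c|P|^3+1$ rounds. By Lemmas~\ref{lem:insert} and~\ref{lem:cover}, each round takes FPT time.

\emph{Property (ii).} Consider the last round. Let $\lambda$ be a dependency of $P$ with at most $k$ nonzero entries. The set $Y=U\cap\spn(\supp\lambda)$ is closed and has at most $q^k=d$ points. Hence some $Z\in\ZZ$ contains $Y$.

Each $u\in\supp\lambda\setminus B_Z$ has a fundamental circuit with respect to $B_Z$ in $M[N_Z]$. By Lemma~\ref{lem:depth}(a), this circuit has fewer than $2^D$ elements. For each such $u$, subtract from $\lambda$ the vector of $N_Z$ that is supported on this circuit and agrees with $\lambda$ at $u$. We obtain a dependency $\lambda'$ of the points of $B_Z$ with at most $k'$ nonzero entries, and $\lambda-\lambda'\in N_Z$.

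The finder reported that $B_Z$ has no circuit of size at most $k'$. So $\lambda'=0$ and $\lambda\in N_Z$. By Lemma~\ref{lem:depth}(b), $\lambda$ is a sum of at most $\rho$ triangle dependencies.
\end{proof}

Theorem~\ref{thm:nd} is now proved. The algorithm uses the class only through $\tau$ and the circuit finder. Apart from the time spent inside the finder, its running time is a polynomial of absolutely bounded degree, multiplied by a factor computable from $\tau$, $q$, $g$ and $|\varphi|$.

\section{FPT on Matroids with No Clique Minor}\label{sec:minor}

To prove Theorem~\ref{thm:minor} we construct a circuit finder. We rely on two known results, whose proofs give computable constants.

\begin{proposition}[Geelen and Whittle~\cite{GW}]\label{prop:growth}
For all $q$ and $t$ there is an $\alpha\ge1$ such that every simple $GF(q)$-representable matroid of rank $r$ with no $M(K_t)$-minor has at most $\alpha r$ elements.
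\end{proposition}

\begin{proposition}[Haussler~\cite{Hau}, in the form stated in~\cite{DHKMU}]\label{prop:packing}
For every $\beta\ge1$ there is a $\gamma$ with the following property. Let $\mathcal S$ be a family of subsets of a finite set $V$ that has at most $\beta m$ distinct intersections with each $m$-element subset of $V$, for all $m\ge1$. If the symmetric difference of any two distinct members has size at least $\delta\ge1$, and $|\mathcal S|\ge2$, then $|\mathcal S|\le\gamma|V|/\delta$.
\end{proposition}

\subsection{Finding a Short Circuit}

The packing argument in the next proof is due to Davies et al.~\cite{DHKMU}. Related algorithms that turn density bounds into short circuits or cocircuits appear in~\cite{CCZ,CXZ}.

\begin{lemma}\label{lem:finder}
There is a polynomial-time algorithm that, given $k$ and a matrix $A$ over $GF(q)$ such that $M(A)$ has no $M(K_t)$-minor, either returns a circuit of size at most $c(q,t)\cdot k$ or correctly reports that there is no circuit of size at most $k$. The function $c$ is computable.
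\end{lemma}

\begin{proof}
Write $\nu(Y)=|Y|-\rank(Y)$. The function
\[
|Y|-(k+1)\nu(Y)=(k+1)\rank(Y)-k|Y|
\]
is submodular, so it can be minimized over $Y\subseteq E$ in polynomial time~\cite{GLS}. It is negative on every circuit of size at most $k$. If its minimum is nonnegative, we report that there is no such circuit.

Otherwise we have a set $Y$ with $|Y|<(k+1)\nu(Y)$. If $\nu(Y)=1$, then $Y$ is a dependent set of size at most $k$, and we return its circuit. Assume that $\nu(Y)\ge2$. Choose a basis $B$ of $Y$, and represent the restriction to $Y$ as $[I\mid A']$ with rows indexed by $B$. We may assume that the $\nu(Y)$ columns of $A'$ are distinct, since two equal columns form a dependent set.

Associate with each column $e$ of $A'$ the set $\{(u,A'_{u,e}):u\in B\}\subseteq B\times\F$. Its intersection with an $m$-element subset of $B\times\F$ is determined by its entries in at most $m$ rows. Deleting the other rows corresponds to contracting elements of $B$. By Proposition~\ref{prop:growth}, at most $(q-1)\alpha m+1\le q\alpha m$ distinct columns remain.

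Apply Proposition~\ref{prop:packing} with $\beta=q\alpha$. Two columns of $A'$ differ in at most
\[
\gamma q|B|/\nu(Y)<\gamma q(k+1)
\]
rows, and we find them by comparing all pairs. Together with the elements of $B$ that index these rows, they form a dependent set. Return a circuit in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
We may assume that $t\ge3$. Matroids with no $M(K_t)$-minor form a restriction-closed class, and they are $\tau$-sparse for the constant function $\tau=t$. Run the algorithm of Section~\ref{sec:nd} with the finder of Lemma~\ref{lem:finder}. All its constants, and the function $\tau^*$, are computable from $q$, $t$ and $k=|\varphi|$. When applying Lemma~\ref{lem:uniform}, let $\kappa$ encode the triple $(q,t,k)$. This gives one algorithm for all $q$ and $t$.
\end{proof}

\subsection{Duals of Perturbed Graphic Matroids}

\SC{} is a first-order problem when the set $T$ of terminals is a color. It states that, for some $j\le k$, there are $x_1,\dots,x_j\notin T$ such that every $y\in T$ satisfies one of the $q^j$ equations $a_y=\sum_i\lambda_ia_{x_i}$. So the next corollary extends the fixed-parameter tractability in~\cite[Theorem~2]{FGLSZ} to all first-order problems. It does not need the perturbation as input.

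\begin{corollary}\label{cor:dual}
Consider the binary matroids $M$ such that $M^*$ is represented by $I(G)+R$, where $I(G)$ is the incidence matrix of a graph and $\rank R\le r$. On these matroids, \CT{} is FPT parameterized by $r+|\varphi|$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:minor}, it suffices to show that $M$ has no $M(K_t)$-minor for $t=2^{r+4}$. Let $W$ and $W'$ be the row spaces of $I(G)+R$ and $I(G)$. Then $M=M[W]$, and $M[W']$ is cographic. The space $W_0=\{yI(G):yR=0\}$ has codimension at most $r$ in both $W$ and $W'$. Taking a minor intersects these spaces with a coordinate subspace and then erases coordinates. Neither operation increases the codimensions.

Suppose that some minor of $M[W]$ is $M(K_t)$. The corresponding minor of $M[W_0]$ is then simple and has rank at most $t-1+r$. The corresponding minor of $M[W']$ is its image under a linear map whose kernel has dimension at most $r$. So it has at least $2^{-r}\binom t2=8(t-1)$ distinct vectors. But a binary representation of a cographic matroid of rank at most $t-1+r$ has at most $3(t-1+r)+1<8(t-1)$ distinct vectors.
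\end{proof}

\section{Hardness}\label{sec:hardness}

We now show that sparsity is necessary. The reduction adapts the usual one for graphs~\cite{DKT}. A cycle matroid has no vertices, so we represent them by edges to an apex.

\begin{theorem}\label{thm:hard}
Let $\MM$ be a restriction-closed class of $\F$-representable matroids that is not nowhere dense. Then \MC{} is AW[$*$]-hard on $\MM$, even without colors and with independence predicates only.
\end{theorem}

\begin{proof}
For some $\ell$, the class contains $M(K_t^{(\ell)})$ for every $t$. So it contains $M(H^{(\ell)})$ for every simple graph $H$.

Model checking on graphs is AW[$*$]-hard~\cite{DFT}. It remains so on bipartite graphs of minimum degree at least two. Indeed, subdivide each edge once and attach two $4$-cycles at each original vertex. The original vertices are then those of degree at least four, and two of them were adjacent exactly when they now have a common neighbor.

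Let $G$ be bipartite with minimum degree at least two. Obtain $H$ by adding a vertex $z$ adjacent to all vertices of $G$, and represent $M(H^{(\ell)})$ by a signed incidence matrix. Call a circuit \emph{short} if it has $3\ell$ elements. Short circuits correspond to the triangles $zuv$ with $uv\in E(G)$. Call the path that replaces $zv$ the \emph{spoke} of $v$. Then:
\begin{itemize}
\item an element lies on a spoke if and only if it lies in at least two short circuits;
\item two such elements lie on the same spoke if and only if at least two short circuits contain both;
\item they lie on the spokes of adjacent vertices if and only if exactly one short circuit contains both.
\end{itemize}
These conditions are first-order in the independence predicates. Substituting them for the domain, equality and adjacency translates a sentence about $G$ into an equivalent sentence about $M(H^{(\ell)})$.
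\end{proof}

\begin{corollary}\label{cor:minor}
Assume that $\mathrm{FPT}\ne\mathrm{W[1]}$. For a minor-closed class $\MM$ of $\F$-representable matroids, the following are equivalent.
\begin{enumerate}
\item[(a)] Some graphic matroid does not belong to $\MM$.
\item[(b)] \MC{} is FPT on $\MM$.
\item[(c)] \RI{} is FPT on $\MM$, parameterized by the size of the pattern.
\item[(d)] Counting the circuits of size $k$ is FPT on $\MM$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every graphic matroid is a minor of some $M(K_t)$, so (a) implies the other statements by Theorem~\ref{thm:minor}. Suppose that (a) fails. A simple graph $G$ has a $k$-clique if and only if $M(G)$ has a restriction isomorphic to $M(K_k)$. Hence (c) fails, and so does (b). Counting cycles of length $k$ in graphs is \#W[1]-hard~\cite{FG04}, so (d) fails.
\end{proof}

\begin{corollary}\label{cor:restr}
Assume that $\mathrm{FPT}\ne\mathrm{AW}[*]$. Let $\MM$ be a restriction-closed class of $\F$-representable matroids which, if nowhere dense, is effectively so. The following are equivalent.
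\begin{enumerate}
\item[(a)] \MC{} is FPT on $\MM$.
\item[(b)] $\MM$ is nowhere dense and \SC{} is FPT on $\MM$.
\item[(c)] $\MM$ is nowhere dense and \ES{} is FPT on $\MM$.
\item[(d)] $\MM$ is nowhere dense and has a circuit finder.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:hard} shows that (a) implies (b). Trying each element as the only terminal gives (c). Given (c), delete elements as long as a dependent set of size at most $k$ remains. This finds a circuit, so (d) holds with $g(k)=k$. Finally, (d) implies (a) by Theorem~\ref{thm:nd}.
\end{proof}

The same border can be described without complexity assumptions. Say that a formula $\varphi(\bar x,\bar y)$ \emph{realizes} a bipartite graph in a structure if tuples can be assigned to its vertices so that $\varphi$ defines adjacency between the two sides. A class is \emph{dependent} if no formula realizes all finite bipartite graphs in its members. It is \emph{stable} if no formula realizes all half-graphs, in which $u_i$ is adjacent to $v_j$ exactly when $i\le j$. It is \emph{monadically stable} if it stays stable when arbitrary colors are added. Nowhere dense classes of colored graphs are stable~\cite{AA}.

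\begin{theorem}\label{thm:stable}
For a restriction-closed class $\MM$ of matroids representable over a finite field $\F$, the following are equivalent: $\MM$ is nowhere dense; $\MM$ is monadically stable; $\MM$ is dependent.
\end{theorem}

\begin{proof}
Let $\MM$ be nowhere dense, and fix a formula $\varphi$. Running time is now irrelevant, so we may use exhaustive search as the finder in Lemma~\ref{lem:main}, and $\tau$ need not be computable. Apply the translation of Section~\ref{sec:reduction}, and the encoding from Lemma~\ref{lem:uniform} with $\kappa=1$. We obtain a nowhere dense class of colored graphs and one formula that defines in them the same tuples as $\varphi$. By~\cite{AA}, $\varphi$ does not realize all half-graphs. So $\MM$ is monadically stable.

A monadically stable class is dependent by definition. Finally, suppose that $\MM$ is not nowhere dense. The adjacency formula from the proof of Theorem~\ref{thm:hard} realizes all bipartite graphs of minimum degree at least two, and therefore all their induced subgraphs. So $\MM$ is not dependent.
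\end{proof}

\section{Conclusion}\label{sec:conclusion}

Over a finite field, first-order logic is tractable on a minor-closed class exactly when the class omits a graphic matroid. For restriction-closed classes, the only obstacles are subdivided cliques and the difficulty of finding one short circuit.

We do not know whether the second obstacle really occurs: is \ES{} W[1]-hard on some effectively nowhere dense class? A candidate is the class of restrictions of $n$-element matroids with at most one circuit of size at most $\log n$. Geelen, Gerards and Whittle~\cite{GGW} conjectured that the girth is computable in polynomial time on every proper minor-closed class of binary matroids. Such an algorithm supplies a circuit finder for every subclass.

We close with two further questions. First, does Theorem~\ref{thm:minor} hold for matroids given by an independence oracle, with an excluded $U_{2,q+2}$-minor in place of representability? Our proof needs an ambient space in which to take chords. Second, suppose that formulas may test independence in both $M$ and $M^*$. By Theorem~\ref{thm:hard}, a tractable minor-closed class must then omit both $M(K_t)$ and $M(K_t)^*$ for some $t$. Is this sufficient?

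\end{document}
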